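\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\boldsymbol{M}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Per}{\mathrm{Per}}

\begin{document}

\title{Conjugacy of Minimal Subshifts of Zero Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjugacy relation on minimal subshifts of finite topological rank is known to be hyperfinite. We show that on the class of all minimal subshifts of zero entropy, conjugacy and flip conjugacy are amenable. In particular, they are hyperfinite almost everywhere with respect to every Borel probability measure. The same holds for Toeplitz subshifts, of any entropy, whose skeletons contain filled blocks of superlogarithmic length. We prove hyperfiniteness, with no exceptional set, for minimal subshifts with bounded branching, a class which properly contains those treated by Kaya, by Gao--Li--Peng--Sun and by Li--Peng. Finally, we show that the automorphism group of every minimal subshift of zero entropy is amenable, as conjectured by Cyr and Kra.
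\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classification of minimal subshifts up to conjugacy. Since every conjugacy is given by a block code, conjugacy of subshifts is a countable Borel equivalence relation. Clemens \cite{Cl} showed that it is universal among such relations. For minimal subshifts its complexity is unknown. It is not smooth, already for Toeplitz subshifts (Thomas \cite{Th}), and according to \cite{LP}, Deka and Kwietniak have recently shown that it is not universal. The main remaining question is the following. It was asked by Sabok--Tsankov \cite{ST} for Toeplitz subshifts and by Gao \cite{Open} in general.

\begin{problem}[The Hyperfiniteness Problem]\label{prob:main}
Is the conjugacy relation on minimal subshifts hyperfinite?
\end{problem}

There are several partial answers. Sabok--Tsankov \cite{ST} proved that conjugacy is amenable on Toeplitz subshifts with separated holes. Kaya \cite{Kaya} proved that it is hyperfinite on the larger class of Toeplitz subshifts with growing blocks. Gao--Li--Peng--Sun \cite{GLPS} proved hyperfiniteness for Toeplitz subshifts of topological rank $2$ and asked about higher ranks. Very recently, Li--Peng \cite{LP} proved hyperfiniteness for all minimal subshifts of finite topological rank, working in the class of minimal subshifts with finitely many asymptotic tails.

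All of these subshifts have zero entropy, and their asymptotic pairs are severely restricted. Our first theorem assumes zero entropy and nothing else.

\begin{theorem}\label{thm:zero}
The following classification problems for minimal subshifts of zero entropy are amenable, and hence hyperfinite almost everywhere with respect to every Borel probability measure:
\begin{enumerate}
\item[\rm (1)] the conjugacy problem;
\item[\rm (2)] the flip conjugacy problem.
\end{enumerate}
\end{theorem}

This covers, for example, all regular Toeplitz subshifts and all minimal subshifts of polynomial complexity. The method also reaches subshifts of positive entropy. For a Toeplitz subshift $X$, let $B_X(p)$ be the length of the longest filled block in a $p$-skeleton of $X$.

\begin{theorem}\label{thm:toep}
The conjugacy and flip conjugacy problems are amenable on the class of Toeplitz subshifts $X$ such that $\limsup_{p\to\infty} B_X(p)/\log p=\infty$.
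\end{theorem}

Next we consider hyperfiniteness with no exceptional set. Say that a point of a subshift \emph{branches} at $i$ if another point agrees with it on one side of $i$ but not at $i$. A subshift has \emph{bounded branching} if, for each of the two sides, the positions at which any one point branches form a set of uniformly bounded diameter. There may be continuum many asymptotic tails.

\begin{theorem}\label{thm:hyp}
The conjugacy and flip conjugacy problems for minimal subshifts with bounded branching are hyperfinite and not smooth.
\end{theorem}

This class contains the classes of \cite{ST}, \cite{Kaya}, \cite{GLPS} and \cite{LP}, as well as subshifts which belong to none of them (Proposition~\ref{prop:ex} and Example~\ref{ex:rot}).

Finally we turn to automorphism groups. Cyr--Kra \cite{CK} proved that the automorphism group of a minimal subshift is amenable if its complexity is at most $\exp(n^\beta)$ for some $\beta<1/2$. They conjectured that zero entropy suffices (see \cite{FT}). Frisch--Tamuz \cite{FT} proved that zero entropy makes the group sofic. We prove the conjecture.

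\begin{theorem}\label{thm:aut}
The automorphism group of any minimal subshift of zero entropy is amenable.
\end{theorem}

We do not settle Problem~\ref{prob:main}. Every hyperfinite relation is amenable, and the converse is an open problem of Jackson--Kechris--Louveau \cite{JKL}. Thus Theorem~\ref{thm:zero} says that a negative answer to Problem~\ref{prob:main} in zero entropy would also answer their problem negatively. We also do not treat the bi-factor problem of \cite{GLPS}.

Our proofs build on three earlier ideas. Cyr--Kra \cite{CK} observed that automorphisms of small radius which preserve the occurrences of a long word generate a finite group. Frisch--Tamuz \cite{FT} used the fact that, in zero entropy, most words of a suitable length extend uniquely. What we add is to let both the subshift and the word vary along a chain of conjugacies, and to average over the resulting finite sets. The proof of Theorem~\ref{thm:hyp} follows Li--Peng \cite{LP} in using bispecial words and their return words. It shows that the conclusion of \cite[Lemma 4.4]{LP}, which is bounded branching, is all that is needed.

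The paper is organized as follows. Section~\ref{sec:2} contains the preliminaries. In Section~\ref{sec:3} we prove a criterion for amenability, and in Section~\ref{sec:4} we apply it to prove Theorems~\ref{thm:zero} and~\ref{thm:toep}. Theorem~\ref{thm:hyp} is proved in Section~\ref{sec:5} and Theorem~\ref{thm:aut} in Section~\ref{sec:6}. Section~\ref{sec:7} lists open problems.

\section{Preliminaries}\label{sec:2}

\subsection{Descriptive set theory}
Let $E$ be a countable Borel equivalence relation on a standard Borel space. It is \textbf{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. It is \textbf{smooth} if it is Borel reducible to equality on $\mathbb{R}$. It is \textbf{amenable} ($1$-amenable in \cite{JKL}) if there are Borel functions $\lambda^n\colon E\to[0,1]$ such that each $\lambda^n_x=\lambda^n(x,\cdot)$ is a probability measure on the class of $x$, and
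$$ \lim_{n\to\infty}\|\lambda^n_x-\lambda^n_y\|=0\quad\text{whenever } x\,E\,y. $$
Throughout, $\|\cdot\|$ is the $\ell^1$ norm. For a standard Borel space $Z$, let $E_1(Z)$ be the relation of eventual equality on $Z^\N$. We use the following results.

\begin{theorem}[Connes--Feldman--Weiss \cite{CFW}; see {\cite[Section 2.4]{JKL}}]\label{thm:CFW}
If $E$ is amenable and $\mu$ is a Borel probability measure on its domain, then $E$ is hyperfinite on an invariant Borel set of $\mu$-measure $1$.
\end{theorem}

\begin{theorem}\label{thm:dst}
Let $E\subseteq F$ be countable Borel equivalence relations.
\begin{enumerate}
\item[\rm (i)] If $E$ is Borel reducible to some $E_1(Z)$, then $E$ is hyperfinite \cite[Theorem 5.1]{DJK}.
\item[\rm (ii)] If $E$ is hyperfinite and each $F$-class contains finitely many $E$-classes, then $F$ is hyperfinite \cite[Proposition 1.3]{JKL}.
\item[\rm (iii)] If $F$ is smooth, then so is $E$ \cite[Proposition 2.1]{Th}.
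\end{enumerate}
\end{theorem}

We also use a simple estimate. If two probability measures $\alpha,\beta$ on a countable set both dominate a measure of total mass at least $1-\delta$, then
\begin{equation}\label{eq:dom}
\|\alpha-\beta\|\le 2\delta.
\end{equation}

\subsection{Subshifts and conjugacies}
Alphabets are finite subsets of $\N$, intervals are intervals of integers, and $S$ is the shift, $(Sx)(i)=x(i+1)$. Let $\M$ be the standard Borel space of all infinite minimal subshifts. There are only countably many finite minimal subshifts, and we disregard them.

For $X\in\M$, let $L(X)$ be the set of nonempty words occurring in $X$, and let $c_X(n)$ be the number of such words of length $n$. The \textbf{entropy} of $X$ is $\lim_n \frac1n\log c_X(n)$. Let $X^\bot$ be the subshift obtained by reversing the points of $X$. Subshifts $X,Y$ are \textbf{flip conjugate} if $X$ is conjugate to $Y$ or to $Y^\bot$.

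\begin{lemma}\label{lem:basic} Let $X\in\M$ and let $U\subseteq X$ be nonempty and clopen.
\begin{enumerate}
\item[\rm (i)] For each $t\ge 1$, only finitely many words in $L(X)$ have period $t$.
\item[\rm (ii)] There is $T$ such that for every $x\in X$ there are $a\in[-T,0]$ and $b\in[0,T]$ with $S^ax,S^bx\in U$.
\item[\rm (iii)] There is no half-line on which all points of $U$ agree.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) failed, $X$ would contain a periodic point. Part (ii) follows from minimality and compactness. For (iii), choose $x\in U$ and $t\ge1$ with $S^tx\in U$. If these two points agreed on a half-line, then $x$ would be periodic there, contrary to (i).
\end{proof}

A map $\varphi\colon X\to Y$ commuting with $S$ has \textbf{radius} $r$ if $\varphi(x)(0)$ depends only on $x[-r,r]$. A conjugacy $\varphi\colon X\to Y$ has \textbf{size} at most $r$, where $r\geq 1$, if $\varphi$ and $\varphi^{-1}$ have radius $r$ and both $X$ and $Y$ are contained in $\{0,\dots,r\}^\Z$. By the Curtis--Hedlund--Lyndon theorem, every conjugacy has finite size.

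Let $\Conj(X)$ be the countable set of all conjugacies from $X$ onto members of $\M$. For a conjugacy $\varphi\colon X\to Y$, the map $\psi\mapsto\psi\circ\varphi$ is a bijection from $\Conj(Y)$ to $\Conj(X)$. We write $\varphi^*\lambda$ for the image of a measure $\lambda$ under this bijection.

Clopen sets are coded by finite sets of words, and conjugacies by block codes. Equality and inclusion of coded clopen sets, their images under coded conjugacies, and equality of coded maps can all be read off from finitely many words of $L(X)$. Our constructions use only these operations, quantifiers over countable sets, and countable sums. They are therefore Borel in $X$.

\subsection{Toeplitz subshifts}
For a sequence $x$ and $p\ge1$, let
$$\Per_p(x)=\{i\in\Z\colon x(i+kp)=x(i)\text{ for all }k\in\Z\}.$$
A \textbf{Toeplitz subshift} is the orbit closure of a sequence $x$ with $\bigcup_p\Per_p(x)=\Z$; see \cite{Do,Wi}. The maximal intervals contained in $\Per_p(x)$ are the \textbf{filled blocks} of the $p$-skeleton of $x$.

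For any $X\in\M$, the minimal sets of $S^p$ form a partition $\mathcal{C}_p(X)$ of $X$ into at most $p$ clopen sets, which $S$ permutes cyclically. Conjugacies preserve these partitions. If $x\in U\in\mathcal{C}_p(X)$, then the $S^p$-orbit of $x$ is dense in $U$, and so
\begin{equation}\label{eq:per}
i\in\Per_p(x)\iff\text{all points of $U$ agree at $i$}.
\end{equation}
In particular, the lengths of the filled blocks do not depend on $x\in X$. We let $B_X(p)$ be the largest of them, or $0$ if there is none. A Toeplitz subshift has \textbf{growing blocks} \cite{Kaya} if, along a period structure $p_0\mid p_1\mid\cdots$, the length of the shortest filled block of the $p_n$-skeleton tends to infinity.

\section{Markers and Amenability}\label{sec:3}

In this section we attach finite sets of conjugacies to the clopen subsets of a minimal subshift. We then reduce amenability to the problem of choosing a clopen set at random in an almost invariant way.

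\subsection{A finiteness lemma}
A \textbf{marker} of $X\in\M$ is a nonempty clopen set $U\subseteq X$. Its \textbf{depth} $d(U)$ is the largest $k\ge0$ such that all points of $U$ agree on $[-k,k]$, or $-1$ if there is no such $k$. If $\varphi$ is a conjugacy of size at most $r$, then
\begin{equation}\label{eq:lip}
|d(\varphi U)-d(U)|\le r.
\end{equation}

\begin{definition}
Let $m\ge1$. An \textbf{$m$-step} from $(X,U)$ to $(Y,V)$ is a conjugacy $\varphi\colon X\to Y$ of size at most $m$ such that $\varphi U=V$ and $d(U),d(V)\ge m$. Let $G_m(X,U)\subseteq\Conj(X)$ be the set of compositions of finite chains of $m$-steps starting at $(X,U)$. The empty chain is allowed, and gives the identity.
\end{definition}

\begin{lemma}\label{lem:finite}
The set $G_m(X,U)$ is finite. If $\varphi$ is an $m$-step from $(X,U)$ to $(Y,V)$, then $G_m(X,U)=G_m(Y,V)\circ\varphi$.
\end{lemma}

\begin{proof}
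The second statement holds because the inverse of an $m$-step is an $m$-step.

For the first, take $T$ from Lemma~\ref{lem:basic} (ii), and take $s$ such that membership of $x$ in $U$ depends only on $x[-s,s]$. Let $\psi$ be the composition of a chain of $m$-steps
$$ (X,U)=(X_0,U_0)\to(X_1,U_1)\to\dots\to(X_k,U_k),\qquad k\ge1. $$
We show that $\psi$ has radius $T+s$, whatever $k$ is. Since $X_k\subseteq\{0,\dots,m\}^\Z$, this leaves only finitely many possibilities for $\psi$.

Suppose $x,y\in X$ agree on $[-T-s,T+s]$. Choose $a\in[-T,0]$ and $b\in[0,T]$ with $S^ax,S^bx\in U$. Then also $S^ay,S^by\in U$. Let $x_j,y_j$ be the images of $x,y$ in $X_j$. The four points $S^ax_j$, $S^ay_j$, $S^bx_j$, $S^by_j$ lie in $U_j$. As $d(U_j)\ge m$, the points $x_j,y_j$ agree on $[a-m,a+m]$ and on $[b-m,b+m]$.

Now if $j<k$ and $x_j,y_j$ agree on $[a,b]$, then they agree on $[a-m,b+m]$. Hence $x_{j+1},y_{j+1}$ agree on $[a,b]$. By induction, $\psi(x)$ and $\psi(y)$ agree on $[a,b]$, which contains $0$.
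\end{proof}

Let $u_m(X,U)$ be the uniform probability measure on $G_m(X,U)$. Define a probability measure on $\Conj(X)$ by
$$ \nu_{X,U}=\frac1{d(U)}\sum_{m=1}^{d(U)}u_m(X,U) $$
if $d(U)\ge1$. Otherwise let $\nu_{X,U}$ be the point mass at the identity.

\begin{lemma}\label{lem:nu}
If $\varphi\colon X\to Y$ is a conjugacy of size at most $r$ and $d(U)>r$, then
$$\|\nu_{X,U}-\varphi^*\nu_{Y,\varphi U}\|\le \frac{4r}{d(U)}.$$
\end{lemma}

\begin{proof}
Let $D_0\le D_1$ be the numbers $d(U)$ and $d(\varphi U)$. By \eqref{eq:lip}, $D_0\ge1$ and $D_0\ge D_1-r$. For $r\le m\le D_0$ the map $\varphi$ is an $m$-step, so $u_m(X,U)=\varphi^*u_m(Y,\varphi U)$ by Lemma~\ref{lem:finite}. Thus both measures dominate
$$\frac1{D_1}\sum_{r\le m\le D_0}u_m(X,U),$$
whose mass is at least $1-2r/D_1$. Now apply \eqref{eq:dom}.
\end{proof}

\subsection{A criterion for amenability}

\begin{definition}\label{def:random}
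Let $\boldsymbol{C}\subseteq\M$ be a Borel set closed under conjugacy. A \textbf{marker scheme} on $\boldsymbol{C}$ assigns, in a Borel way, to each $X\in\boldsymbol{C}$ and $n\ge1$ a probability measure $\pi^n_X$ on the markers of $X$, so that the following hold as $n\to\infty$:
\begin{enumerate}
\item[(a)] $\sum_U|\pi^n_X(U)-\pi^n_Y(\varphi U)|\to0$ for every conjugacy $\varphi\colon X\to Y$;
\item[(b)] $\pi^n_X\{U\colon d(U)<k\}\to0$ for every $k$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:reiter}
Suppose $\boldsymbol{C}$ has a marker scheme. Then there are probability measures $\lambda^n_X$ on $\Conj(X)$, depending on $X\in\boldsymbol{C}$ in a Borel way, such that
\begin{equation}\label{eq:reiter}
\lim_{n\to\infty}\|\lambda^n_X-\varphi^*\lambda^n_Y\|=0\quad\text{for every conjugacy }\varphi\colon X\to Y.
\end{equation}
Consequently, conjugacy is amenable on $\boldsymbol{C}$. If $\boldsymbol{C}$ is closed under reversal, then flip conjugacy is also amenable on $\boldsymbol{C}$.
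\end{proposition}

\begin{proof}
Let $\lambda^n_X=\sum_U\pi^n_X(U)\,\nu_{X,U}$. Suppose $\varphi\colon X\to Y$ has size at most $r$, and let $k>r$. Since $U\mapsto\varphi U$ is a bijection between the markers of $X$ and those of $Y$, Lemma~\ref{lem:nu} gives
$$ \|\lambda^n_X-\varphi^*\lambda^n_Y\|\le\sum_U|\pi^n_X(U)-\pi^n_Y(\varphi U)|+2\pi^n_X\{U\colon d(U)<k\}+\frac{4r}k. $$
Letting $n\to\infty$ and then $k\to\infty$, we obtain \eqref{eq:reiter}.

Let $\bar\lambda^n_X$ be the image of $\lambda^n_X$ under $\psi\mapsto\psi(X)$. This is a probability measure on the conjugacy class of $X$. The image of $\varphi^*\lambda^n_Y$ under the same map is $\bar\lambda^n_Y$, so $\|\bar\lambda^n_X-\bar\lambda^n_Y\|\to0$ whenever $X$ and $Y$ are conjugate. For flip conjugacy, use the measures $\frac12(\bar\lambda^n_X+\bar\lambda^n_{X^\bot})$, noting that the reverses of conjugate subshifts are conjugate.
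\end{proof}

\section{The Amenability of Classification Problems}\label{sec:4}

In this section we construct two marker schemes. The first uses cylinder sets, and the second uses the partitions $\mathcal{C}_p(X)$.

\subsection{Subshifts of zero entropy}
Let $\M_0$ be the set of all $X\in\M$ of zero entropy. It is Borel, and closed under conjugacy and reversal. Let $\mathcal{P}_\ell(X)$ be the partition of $X$ according to $x[-\ell,\ell]$, and let $q_X(\ell)=c_X(2\ell+1)$ be its cardinality.

\begin{lemma}\label{lem:count}
Let $\varphi\colon X\to Y$ be a conjugacy of size at most $r$, and let $\ell\ge r$. Let $\alpha$ and $\beta$ be the uniform probability measures on $\mathcal{P}_\ell(X)$ and on $\varphi^{-1}\mathcal{P}_\ell(Y)$, regarded as measures on the markers of $X$. Then
$$ \|\alpha-\beta\|\le4\log\frac{q_X(\ell+r)}{q_X(\ell-r)}. $$
\end{lemma}

\begin{proof}
Write $q^\pm=q_X(\ell\pm r)$. Both partitions refine $\mathcal{P}_{\ell-r}(X)$ and are refined by $\mathcal{P}_{\ell+r}(X)$. In particular, each has at most $q^+$ cells.

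At most $q^+-q^-$ cells of $\mathcal{P}_{\ell-r}(X)$ are split by $\mathcal{P}_{\ell+r}(X)$. The other cells, of which there are at least $2q^--q^+$, belong to both partitions. Each of them has mass at least $1/q^+$ under both $\alpha$ and $\beta$. By \eqref{eq:dom},
$$\|\alpha-\beta\|\le4\left(1-\frac{q^-}{q^+}\right)\le4\log\frac{q^+}{q^-}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:zero}
$\M_0$ has a marker scheme.
\end{proposition}

\begin{proof}
Let $\pi^n_X$ be the average, over $n<\ell\le2n$, of the uniform measures on $\mathcal{P}_\ell(X)$. It is supported on markers of depth greater than $n$, so condition (b) of Definition~\ref{def:random} holds. If $\varphi\colon X\to Y$ has size at most $r\le n$, then by Lemma~\ref{lem:count} and telescoping,
$$ \sum_U|\pi^n_X(U)-\pi^n_Y(\varphi U)|\le\frac4n\sum_{\ell=n+1}^{2n}\log\frac{q_X(\ell+r)}{q_X(\ell-r)}\le\frac{8r\log q_X(2n+r)}{n}. $$
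The right side tends to $0$ because $X$ has zero entropy.
\end{proof}

Theorem~\ref{thm:zero} now follows from Propositions~\ref{prop:reiter} and~\ref{prop:zero} and Theorem~\ref{thm:CFW}.

\subsection{Toeplitz subshifts with long blocks}
Let
$$\boldsymbol{L}=\Bigl\{X\in\M\colon \limsup_{p\to\infty}B_X(p)/\log p=\infty\Bigr\}.$$
This set is Borel and closed under reversal. It is closed under conjugacy, since a conjugacy of size at most $r$ changes $B_X(p)$ by at most $2r$. By Proposition~\ref{prop:reiter}, Theorem~\ref{thm:toep} is a consequence of the following.

\begin{proposition}
$\boldsymbol{L}$ has a marker scheme.
\end{proposition}

\begin{proof}
Fix $X\in\boldsymbol{L}$ and $n\ge1$. For $p\ge1$ and $U\in\mathcal{C}_p(X)$, put
$$ w(p,U)=p^{-3}e^{d(U)/n}. $$
Define $W_0=n$ and $W_p=W_{p-1}+\sum_{U\in\mathcal{C}_p(X)}w(p,U)$. By \eqref{eq:per}, some $U\in\mathcal{C}_p(X)$ has depth at least $B_X(p)/2-1$. Since $X\in\boldsymbol{L}$, the numbers $w(p,U)$ are unbounded, and so $W_p\to\infty$.

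Give the pair $(p,U)$ the mass
$$ \frac{n\,w(p,U)}{W_{p-1}W_p}. $$
The total mass is $n\sum_{p\geq 1}(1/W_{p-1}-1/W_p)=1$. Let $\pi^n_X$ be the distribution of $U$.

Since $W_p\ge n$ and $|\mathcal{C}_p(X)|\le p$, the markers of depth less than $k$ have total mass at most $n^{-1}e^{k/n}\sum_pp^{-2}$. This proves condition (b).

Let $\varphi\colon X\to Y$ have size at most $r$. It maps $\mathcal{C}_p(X)$ onto $\mathcal{C}_p(Y)$. By \eqref{eq:lip}, it changes each $w(p,U)$, and hence each $W_p$, by a factor between $e^{-r/n}$ and $e^{r/n}$. Therefore the masses of $(p,U)$ and $(p,\varphi U)$ differ by a factor of at most $e^{3r/n}$. The sum in condition (a) is thus at most $e^{3r/n}-1$, which tends to $0$.
\end{proof}

The following version of a construction of Williams \cite{Wi} shows that Theorem~\ref{thm:toep} is not contained in Theorem~\ref{thm:zero}.

\begin{example}
Let $p_0=1$ and $p_{j+1}=2^{j+3}p_j$. Build a binary Toeplitz sequence by filling, at stage $j\ge 0$, all empty positions in $[-p_j,p_j)$ and repeating these values with period $p_{j+1}$. Its orbit closure $X$ satisfies $B_X(p_{j+1})\ge2p_j\geq 2^{j+1}$, while $\log p_{j+1}=O(j^2)$.

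Stage $j$ fills a set of density at most $2^{-j-2}$. So just before stage $i$, the block $[0,p_i)$ has at least $p_i/2$ empty positions. For $j\ge i$, stage $j$ completes whole blocks $[kp_i,(k+1)p_i)$ and leaves the other such blocks unchanged. Hence, just before stage $j$, the interval $[0,p_j)$ contains such a block which is still in the state it had before stage $i$. We may complete this block as we please.

Treating one completion at each stage, we can arrange that for every $i$ all completions occur. Then $c_X(p_i)\ge2^{p_i/2}$, so $X$ is a member of $\boldsymbol{L}$ of positive entropy.
\end{example}

\section{The Hyperfiniteness of Classification Problems}\label{sec:5}

In this section we prove Theorem~\ref{thm:hyp}. In place of a random marker, we find an infinite family of markers which every conjugacy preserves, up to shifts and finitely many exceptions.

\subsection{Bounded branching}
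For $x\in X$, let $\mathrm{Br}^+(x)$ be the set of $i\in\Z$ such that some point of $X$ agrees with $x$ on $(-\infty,i)$ and differs from it at $i$. Define $\mathrm{Br}^-(x)$ in the same way using $(i,\infty)$. The half-lines $x(-\infty,i)$ for $i\in \mathrm{Br}^+(x)$ and $x(i,\infty)$ for $i\in \mathrm{Br}^-(x)$, taken up to translation, are the \textbf{asymptotic tails} of $X$.

\begin{definition}
An integer $M\geq 0$ is a \textbf{branching bound} for $X\in\M$ if $\mathrm{Br}^+(x)$ and $\mathrm{Br}^-(x)$ have diameter at most $M$ for all $x\in X$. We say that $X$ has \textbf{bounded branching} if it has a branching bound, and we then denote the least one by $M(X)$.
\end{definition}

A word in $L(X)$ is \textbf{right special} if it can be followed by two different letters, \textbf{left special} if it can be preceded by two different letters, and \textbf{bispecial} if it is both.

\begin{lemma}\label{lem:words}
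$M$ is a branching bound for $X$ if and only if for every $k>M$ there is $\ell$ with the following property: whenever $|u|\ge\ell$ and $|v|=k$, the words $u$ and $uv$ are not both right special, and the words $u$ and $vu$ are not both left special.
\end{lemma}

\begin{proof}
If $i,i+k\in \mathrm{Br}^+(x)$, then $x[i-\ell,i)$ and $x[i-\ell,i+k)$ are right special for every $\ell\geq 1$. Conversely, suppose $u$ and $uv$ are right special for arbitrarily long $u$, with $|v|=k$. By compactness there are $y,y',z,z'\in X$ which all agree on $(-\infty,0)$, such that $y(0)\ne y'(0)$ and $z,z'$ first differ at $k$. Then $0,k\in \mathrm{Br}^+(z)$. The other side is symmetric.
\end{proof}

Thus the set $\boldsymbol{B}$ of all $X\in\M$ with bounded branching is Borel, and so is the function $M(X)$. Clearly $\boldsymbol{B}$ is closed under reversal. Part (i) of the next proposition is \cite[Lemma 4.4]{LP}.

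\begin{proposition}\label{prop:ex}
A subshift $X\in\M$ has bounded branching in each of the following cases:
\begin{enumerate}
\item[\rm (i)] $X$ has finitely many asymptotic tails;
\item[\rm (ii)] $X$ has finite topological rank;
\item[\rm (iii)] $X$ is a Toeplitz subshift with growing blocks.
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry we consider only $\mathrm{Br}^+$. Let $i<j$ be in $\mathrm{Br}^+(x)$.

For (i), the ordered pair of tails $x(-\infty,i)$, $x(-\infty,j)$ determines $j-i$, since otherwise the first tail would be periodic. So $j-i$ takes only finitely many values.

Part (ii) follows from (i), because a minimal subshift of finite topological rank has finitely many asymptotic tails. This is due to Espinoza--Maass \cite[Theorem 1.2 and the proof of Theorem 1.3]{EM}; see also \cite[Lemma 3.2]{LP}.

For (iii), two points which agree on a half-line lie in the same member of $\mathcal{C}_p(X)$, since these sets are clopen and $S^p$-invariant. By \eqref{eq:per}, $i,j\notin\Per_p(x)$ for every $p$. Fix $n_0$ such that the $p_{n_0}$-skeleton has a filled block. If $j-i>p_{n_0}$, then $(i,j)$ meets $\Per_{p_{n_0}}(x)$. Then $(i,j)$ contains a filled block of the $p_n$-skeleton for every $n\ge n_0$, which contradicts growing blocks.
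\end{proof}

\begin{example}\label{ex:rot}
We describe a member of $\boldsymbol{B}$ which has continuum many asymptotic tails and is not Toeplitz. Let $\alpha\in\mathbb{T}=\mathbb{R}/\Z$ be irrational. By Mycielski's theorem \cite[Theorem 19.1]{Ke}, there is a Cantor set $K\subseteq\mathbb{T}$, contained in an arc of length less than $1/2$, whose translates $K+n\alpha$ are pairwise disjoint. Let $g\colon\mathbb{T}\setminus K\to\{0,1\}$ be a locally constant function which takes both values near every point of $K$.

Let $\widetilde X$ be the set of $(z,x)\in\mathbb{T}\times\{0,1\}^\Z$ such that $x(n)=g(z+n\alpha)$ whenever $z+n\alpha\notin K$. Over each $z\notin K+\Z\alpha$ there is one point of $\widetilde X$, and these points are dense in $\widetilde X$. Over every other $z$ there are two points, which differ in exactly one coordinate. Every orbit closure projects onto $\mathbb{T}$, so $\widetilde X$ is minimal. Let $X$ be its projection to $\{0,1\}^\Z$.

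Suppose $(z,x),(z+\beta,x')\in\widetilde X$ and $x,x'$ agree on a half-line. Then $g(t)=g(t+\beta)$ for a dense set of $t$. This forces $K+\beta=K$, and hence $\beta=0$. It follows that every $\mathrm{Br}^\pm(x)$ has at most one element, and that distinct points of $K$ give distinct tails. It also follows that $X$ factors onto the rotation by $\alpha$. So $X$ is not Toeplitz, since the maximal equicontinuous factor of a Toeplitz subshift is an odometer \cite{Wi}.
\end{example}

\subsection{Bispecial words}
For $w\in L(X)$, let $[w]=\{x\in X\colon x[0,|w|)=w\}$. The \textbf{margin} of $w$ is the largest $k<|w|/2$ such that every $x\in X$ which agrees with $w$ on $[k,|w|-k)$ belongs to $[w]$. For $X\in\boldsymbol{B}$, let $\mathcal{W}(X)$ be the set of bispecial words of margin at least $M(X)$.

\begin{lemma}\label{lem:gap}
Let $X\in\boldsymbol{B}$. Then $X$ has zero entropy, $\mathcal{W}(X)$ is infinite, and for every $k$ only finitely many words in $\mathcal{W}(X)$ have margin $k$.
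\end{lemma}

\begin{proof}
Let $M=M(X)$, let $\mathsf{A}$ be the alphabet, and fix $K>M$. By Lemma~\ref{lem:words}, if $u$ is long enough, then the tree of extensions of $u$ by $K$ letters to the right has at most $M+1$ branching nodes on each branch. Hence $c_X(n+K)\le|\mathsf{A}|^{M+1}c_X(n)$ for all large $n$. As $K$ is arbitrary, $X$ has zero entropy.

Given $k\geq 1$, zero entropy provides $n$ with $c_X(n+2k)<2c_X(n)$. So some word $u$ of length $n$ has only one extension by $k$ letters on both sides. Consider the maximal interval containing $[0,n)$ on which all points of $[u]$ agree. It is finite by Lemma~\ref{lem:basic} (iii), and the word read on it is bispecial with margin at least $k$. Thus $\mathcal{W}(X)$ is infinite.

Finally, let $w$ be bispecial with margin exactly $k\ge M$ and length $n>2k+2$. Some point of $X$ agrees with $w$ on $u=w[k+1,n-k-1)$ but is not in $[w]$. This point must differ from $w$ at $k$ or at $n-k-1$. In the latter case, $u$ and $w[k+1,n)$ are both right special. In the former case, $u$ and $w[0,n-k-1)$ are both left special. Since $k+1>M$, Lemma~\ref{lem:words} bounds $n$.
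\end{proof}

A \textbf{return word} of $w\in L(X)$ is a word $x[i,j)$, where $i<j$ are consecutive occurrences of $w$ in some $x\in X$. There are finitely many return words. Let $\tau(w)$ be the length of the shortest one.

Given an enumeration $\rho_1,\dots,\rho_s$ of the return words, define $\theta(x)(i)=j$ if $w$ occurs in $x$ at $i$ with return word $\rho_j$, and $\theta(x)(i)=0$ if $w$ does not occur at $i$. The map $\theta$ is an injective block code, so $\theta(X)$ is conjugate to $X$. Let $D(X,w)$ be the finite set of subshifts $\theta(X)$ obtained from all enumerations.

\begin{lemma}\label{lem:transport}
Let $\varphi\colon X\to Y$ be a conjugacy of size at most $r$, let $k\geq 0$, and let $w\in L(X)$ be bispecial with margin at least $2r+k$. Then there is a bispecial word $w'\in L(Y)$ of margin at least $k$ such that $\tau(w')=\tau(w)$ and $D(Y,w')=D(X,w)$.
\end{lemma}

\begin{proof}
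Let $n=|w|$, so that $n>4r+2k$, and let $V=\varphi[w]$. All points of $V$ agree on $[r,n-r)$. If $y\in Y$ agrees with them on $[r+k,n-r-k)$, then $\varphi^{-1}(y)$ agrees with $w$ on $[2r+k,n-2r-k)$, and so $y\in V$.

Let $[a,b)\supseteq[r,n-r)$ be the maximal interval on which all points of $V$ agree, and let $w'$ be their common word on it. Then $V=\{y\in Y\colon y[a,b)=w'\}$, and $w'$ is bispecial with margin at least $k$. Moreover, $w$ occurs in $x$ at $i$ if and only if $w'$ occurs in $\varphi(x)$ at $i+a$. Hence $\tau(w')=\tau(w)$.

Let $x,\tilde x\in[w]$ have the same first return time $t$ to $[w]$. We claim that
$$ x[0,t)=\tilde x[0,t)\iff\varphi(x)[a,a+t)=\varphi(\tilde x)[a,a+t). $$
If the left side holds, then $x,\tilde x$ agree on $[0,t+n)$. So $\varphi(x),\varphi(\tilde x)$ agree on $[r,t+n-r)$. They also agree on $[a,b)$, and these two intervals cover $[a,a+t)$. If the right side holds, then $\varphi(x),\varphi(\tilde x)$ agree on $[a,b+t)$. So $x,\tilde x$ agree on $[2r,t+n-2r)$. They also agree on $[0,n)$, and these two intervals cover $[0,t)$.

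Thus $\varphi$ induces a bijection between the return words of $w$ and those of $w'$. For corresponding enumerations, the codings $\theta$ of $X$ and $\theta'$ of $Y$ satisfy $\theta'(\varphi(x))(i+a)=\theta(x)(i)$. Therefore $\theta'(Y)=\theta(X)$.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
For $X\in\boldsymbol{B}$ and $t\ge1$, define
$$ f_t(X)=\bigcup\{D(X,w)\colon w\in\mathcal{W}(X),\ \tau(w)=t\}. $$
A word $w$ with $\tau(w)=t$ has period $t$, so there are finitely many such words by Lemma~\ref{lem:basic} (i). Hence $f_t(X)$ is a finite set of subshifts conjugate to $X$. Since $\mathcal{W}(X)$ is infinite, $f_t(X)$ is nonempty for infinitely many $t$. We claim that $X,Y\in\boldsymbol{B}$ are conjugate if and only if $f_t(X)=f_t(Y)$ for all large $t$.

If the latter holds, then $X$ and $Y$ have a common conjugate. Conversely, let $\varphi\colon X\to Y$ be a conjugacy of size at most $r$. By Lemma~\ref{lem:gap}, only finitely many words in $\mathcal{W}(X)$ have margin less than $2r+M(Y)$. So for all large $t$, Lemma~\ref{lem:transport} applies with $k=M(Y)$ to every $w\in\mathcal{W}(X)$ with $\tau(w)=t$. It gives $f_t(X)\subseteq f_t(Y)$. The reverse inclusion follows by symmetry.

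Thus $X\mapsto(f_t(X))_t$ is a Borel reduction of conjugacy on $\boldsymbol{B}$ to $E_1(Z)$, where $Z$ is the standard Borel space of finite subsets of $\M$. By Theorem~\ref{thm:dst} (i), conjugacy on $\boldsymbol{B}$ is hyperfinite. Each flip conjugacy class contains at most two conjugacy classes, so flip conjugacy on $\boldsymbol{B}$ is hyperfinite by Theorem~\ref{thm:dst} (ii).

Conjugacy is not smooth on Toeplitz subshifts of topological rank $2$ \cite[Theorem 1.2]{GLPS}, and these belong to $\boldsymbol{B}$ by Proposition~\ref{prop:ex}. So conjugacy is not smooth on $\boldsymbol{B}$. By Theorem~\ref{thm:dst} (iii), neither is flip conjugacy.
\end{proof}

\section{Automorphism Groups}\label{sec:6}

In this section we prove Theorem~\ref{thm:aut}. The point is that Proposition~\ref{prop:reiter} gives measures on conjugacies, and not only on their ranges.

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
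A finite subshift has a finite automorphism group, so let $X\in\M_0$. Let $\lambda^n_X$ be the measures given by Propositions~\ref{prop:reiter} and~\ref{prop:zero}.

The countable group $\Aut(X)$ acts freely on $\Conj(X)$ by composition on the right. Choose one representative from each orbit. Write each $\psi\in\Conj(X)$ uniquely as $\psi_0\circ h(\psi)$, where $\psi_0$ is a representative and $h(\psi)\in\Aut(X)$. Then $h(\psi\circ g)=h(\psi)\circ g$ for all $g\in\Aut(X)$.

Let $\mu_n$ be the image of $\lambda^n_X$ under $h$, and let $\mu_ng$ be its right translate by $g$. By \eqref{eq:reiter},
$$ \|\mu_n-\mu_ng\|\le\|\lambda^n_X-g^*\lambda^n_X\|\to0\quad\text{for every }g\in\Aut(X). $$
This is Reiter's condition, so $\Aut(X)$ is amenable.
\end{proof}

\section{Open Problems}\label{sec:7}

We close with the parts of Problem~\ref{prob:main} that our methods do not reach.

\begin{problem}
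Is conjugacy hyperfinite on all minimal subshifts of zero entropy? Is it hyperfinite on regular Toeplitz subshifts?
\end{problem}

Section~\ref{sec:4} chooses a deep marker at random. Section~\ref{sec:5} makes a canonical choice, using the gap between bounded and large margins in Lemma~\ref{lem:gap}. We do not know how to remove the randomness when there is no such gap.

By Theorems~\ref{thm:zero} and~\ref{thm:toep}, the amenability of conjugacy on all Toeplitz subshifts reduces to the following case.

\begin{problem}
Is conjugacy amenable on the Toeplitz subshifts $X$ of positive entropy with $B_X(p)=O(\log p)$?
\end{problem}

Lemma~\ref{lem:finite} holds in every entropy, but we have no marker scheme on all of $\M$. Such a scheme would also answer the next question positively.

\begin{problem}
Is the automorphism group of every minimal subshift amenable?
\end{problem}

Finally, Lemma~\ref{lem:finite} uses that every step can be inverted, and so it does not apply to factor maps.

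\begin{problem}
Is the bi-factor relation amenable on minimal subshifts of zero entropy?
\end{problem}

\end{document}
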